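\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{thma}{Theorem}\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}{Corollary}\renewcommand{\thecora}{\Alph{cora}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rob}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\const}{\mathrm{const}}
\newcommand{\cl}{\operatorname{cl}}

\title{\bf Persistence of Heterodimensional Cycles of Arbitrary Coindex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We prove that every diffeomorphism with a heterodimensional cycle, of any coindex, is a $C^1$-limit of diffeomorphisms with robust heterodimensional dynamics. This was known in coindex 1 and for a special class of cycles of coindex 2. The approximation holds in $C^r$ for every $r<1+1/\Theta$, where $\Theta$ is an explicit function of the Lyapunov exponents of the two periodic orbits. It holds in $C^\infty$ if $\Theta<1$, and also, whatever $\Theta$ is, under each of three explicit conditions on the cycle. The proof uses the global shape of the manifold of heteroclinic orbits.

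\tableofcontents

\section{Introduction}

In this paper we remove the assumption on the coindex from the persistence theorem for heterodimensional cycles. We do so for all cycles in the $C^1$ topology and in a range of H\"older topologies beyond it, and for large classes of cycles in the $C^\infty$ topology.

Throughout, $f$ is a diffeomorphism of a closed $d$-dimensional manifold. The index of a transitive hyperbolic set is the dimension of its unstable bundle.

\begin{defi}[Heterodimensional cycles]
A \emph{heterodimensional cycle of coindex $k\ge1$} consists of hyperbolic periodic orbits $L_1$ and $L_2$ of indices $u$ and $u+k$, an orbit $\Gamma^0\subset W^u(L_1)\cap W^s(L_2)$, and an orbit $\Gamma^1\subset W^u(L_2)\cap W^s(L_1)$.
\end{defi}

\begin{defi}[Robust heterodimensional dynamics]
A diffeomorphism has \emph{$C^1$-robust heterodimensional dynamics} if it has hyperbolic basic sets $\Lambda_1,\Lambda_2$ of different indices whose continuations satisfy $W^u(\Lambda_1)\cap W^s(\Lambda_2)\ne\emptyset$ and $W^u(\Lambda_2)\cap W^s(\Lambda_1)\ne\emptyset$ for all $C^1$-close diffeomorphisms. We denote by $\Rob^r$ the $C^r$-closure of the set of such $C^r$ diffeomorphisms.
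\end{defi}

We allow any real $r\in[1,\infty]$. For non-integer $r$, the class $C^r$ means the closure of $C^\infty$ in the H\"older norm; it contains $C^{r'}$ for every $r'>r$.

A diffeomorphism with a cycle of coindex 1 belongs to $\Rob^1$ by a theorem of Bonatti and D\'iaz \cite{BD08}, and to $\Rob^r$ for every $r$ by a theorem of Li and Turaev \cite{LT24}. For higher coindex the problem is recorded as open in \cite{BDP22}, in the discussion of Question 1 there. The closest result we know is due to Barrientos, D\'iaz, Ki, Lizana and P\'erez \cite{BDKLP}. They obtain robust cycles of coindices 1 and 2, by $C^1$-small perturbations, from \emph{non-escaping} cycles of coindex 2. These are partially hyperbolic cycles that contain heteroclinic orbits both in the strong-stable manifold of $L_1$ and in the strong-unstable manifold of $L_2$.

To state our result, we need five Lyapunov exponents. Let $\chi_1$ be the largest exponent of $L_1$ and $-\alpha_1$ its largest negative exponent. Let $-\chi_2$ be the smallest exponent of $L_2$, let $\alpha_2$ be its smallest positive exponent, and let $\beta$ be its $k$-th smallest positive exponent, counted with multiplicity. Put
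\[
\Theta=\frac{\chi_1}{\alpha_1}+\frac{\chi_2}{\alpha_2}\Big(1+\frac{\beta}{\alpha_1}\Big).
\]

\begin{thma}\label{A}
Let a $C^r$ diffeomorphism $f$ have a heterodimensional cycle of any coindex. If $r<1+1/\Theta$, or if $\Theta<1$ and $r\le\infty$ is arbitrary, then $f\in\Rob^r$.
\end{thma}

The first inequality always holds for $r=1$.

\begin{cora}
Every $C^1$ diffeomorphism with a heterodimensional cycle can be $C^1$-approximated by diffeomorphisms with $C^1$-robust heterodimensional dynamics.
\end{cora}

Thus the $C^1$ version of Palis's density conjecture \cite{Pa00} is unchanged if heterodimensional cycles are replaced in it by robust heterodimensional dynamics.

\subsection{Higher regularity without conditions on $\Theta$}

Order the stable multipliers of $L_1$ and the unstable multipliers of $L_2$ as
\[
1>|\lambda_1|\ge|\lambda_2|\ge\dots,\qquad 1<|\gamma_1|\le|\gamma_2|\le\dots .
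\]
We call $\lambda_1$ and $\gamma_1$ the \emph{central multipliers}. We say that $\lambda_1$ is \emph{simple} if it is an algebraically simple multiplier and no multiplier other than $\lambda_1,\bar\lambda_1$ has the same modulus. The remaining stable multipliers then define the strong-stable manifold $W^{ss}(L_1)$. The manifold $W^{uu}(L_2)$ is defined symmetrically.

\begin{thma}\label{B}
Let a $C^r$ diffeomorphism $f$, $1\le r\le\infty$, have a heterodimensional cycle of coindex $k\ge2$. Then $f\in\Rob^r$ if $f$ or $f^{-1}$ satisfies one of the following conditions.
\begin{itemize}
\item[(i)] The orbit $\Gamma^1$ lies in a compact locally maximal invariant set $K$ with $K\cap W^u(L_1)=L_1$ and $K\cap W^s(L_2)=L_2$.
\item[(ii)] The multiplier $\lambda_1$ is simple and $\Gamma^1\subset W^{ss}(L_1)$.
\item[(iii)] The multiplier $\lambda_1$ is simple and non-real, and either $k=2$ or $|\gamma_{k-1}|<|\gamma_k|$.
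\end{itemize}
\end{thma}

Condition (i) says that $L_1$ is an attractor and $L_2$ a repeller for $f|_K$. It holds, for example, when $f$ is obtained from a Morse--Smale diffeomorphism by a modification away from the chains of connections that lead from $L_2$ to $L_1$. Condition (ii) includes the non-escaping cycles of \cite{BDKLP}, now in every smoothness class.

\begin{rem}
We do not prove the statement for all cycles and all $r$. It remains open when $\Theta\ge1$, $r\ge1+1/\Theta$ and Theorem~\ref{B} does not apply. The restriction enters only through Theorem~\ref{T3} below, which is a substitute for a $C^r$ connecting lemma. We do not claim that the robust dynamics have coindex $k$, or lie near the four orbits of the cycle. Flows and analytic systems, which \cite{LT24} covers in coindex 1, are not considered.
\end{rem}

\subsection{The method and earlier work}

As explained in \cite{BDKLP}, a cycle of higher coindex may have too little recurrence in its neighborhood. We therefore use the whole $k$-dimensional manifold $\Sigma$ of heteroclinic points leading from $L_2$ to $L_1$. In a suitable limit, the first-return maps become a correspondence on a curve or a surface $S\subset\Sigma$. If $S$ is a curve, a maximization over $S$ produces a cycle of coindex 1. If $S$ is a surface, a fold produces a homoclinic tangency to a saddle-focus. These arguments can fail only when $\Sigma$ approaches $W^{ss}(L_1)$ or $W^{uu}(L_2)$ exponentially fast in the transition time. That speed then lets us create an actual intersection with one of these manifolds.

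We conclude by means of two known theorems.
\begin{itemize}
\item[{\bf(LT)}] \cite[Theorem A]{LT24}. A $C^\infty$ diffeomorphism with a cycle of coindex 1 belongs to $\Rob^\infty$.
\item[{\bf(LLST)}] \cite[Theorem 1 and Section 2.2]{LLST}. Let a $C^\infty$ diffeomorphism have a homoclinic tangency to a hyperbolic periodic orbit. Suppose that the unstable multipliers nearest to the unit circle are a simple non-real pair $\gamma e^{\pm i\omega}$, and that all stable multipliers have modulus less than $1/\gamma$. Then the diffeomorphism belongs to $\Rob^\infty$.
\end{itemize}
The second is used only in Section~\ref{sec:focus}.

Several ingredients have precedents. The shape of $\Sigma$ plays a role in coindex 1 in the work of D\'iaz and Rocha \cite{DR92}. Pairs of orbits meeting the same strong-stable leaf are used by Li and Turaev \cite{LT17,LT20,LT24}. The cross-form of return maps goes back to Shilnikov \cite{Sh67}, and the quadratic limit map of Section~\ref{sec:focus} appears in \cite{GST08}. Counting the time spent near a saddle in order to connect invariant manifolds is an idea of Ma\~n\'e \cite{Ma87}. Perturbations by interpolation along an orbit are used by Kaloshin and Hunt \cite{KH07}.

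Section~\ref{sec:results} states three theorems and derives Theorems~\ref{A} and~\ref{B} from them. Section~\ref{sec:return} computes the limit of the first-return maps. Sections~\ref{sec:local}--\ref{sec:closing} prove the three theorems.

\section{Robust heterodimensional dynamics and the heteroclinic manifold}\label{sec:results}

By (LT) and the smoothing in Lemma~\ref{lem:gen} below, we may assume $k\ge2$. Put $s=d-u-k$; the existence of $\Gamma^0$ implies $u,s\ge1$. Since $\Rob^r$ is closed, we may make arbitrarily small perturbations at any stage.

\subsection{Local maps near the periodic orbits}

Let $\tau_j$ be the period of $L_j$ and $F_j=f^{\tau_j}$. Choose $O_j\in L_j$ so that $\Gamma^1$ meets $W^s(O_1)\cap W^u(O_2)$. Invariant manifolds of $O_j$ refer to $F_j$. Our first non-degeneracy condition is the following.

\smallskip\noindent{\bf C1.} The map $f$ is $C^\infty$. The multipliers of each $O_j$ are distinct and non-resonant, and two of them have equal moduli only if they are conjugate. The arguments of non-real multipliers are irrational multiples of $\pi$.
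\smallskip

By Sternberg's theorem \cite{St58}, there are $C^\infty$ coordinates $(x,w)\in\R^{s+k}\times\R^u$ near $O_1$ and $(y,v)\in\R^{u+k}\times\R^s$ near $O_2$ in which
\[
F_1(x,w)=(Ax,A_uw),\qquad F_2(y,v)=(By,B_sv).
\]
Here $A,B_s$ are contracting and $A_u,B$ are expanding. All four matrices are block-diagonal, with $1\times1$ blocks and conformal $2\times2$ blocks. The coordinates $y_i$ are ordered as the $\gamma_i$. By iterating $F_j$ we transport the coordinates along the stable and unstable manifolds of $O_j$. In particular, $x$ is a global coordinate on $W^s(O_1)$ and $y$ is a global coordinate on $W^u(O_2)$.

Let $V$ be the real eigenspace of $\lambda_1$, so $\dim V\in\{1,2\}$, and let $h=h(x)\in V$ be the component of $x$ in $V$. Let $y^c$ be the component of $y$ in the real eigenspace of $\gamma_1$. Then $W^{ss}(O_1)=\{h=0\}\subset W^s(O_1)$ and $W^{uu}(O_2)=\{y^c=0\}\subset W^u(O_2)$. We also write $A$ for $A|_V$.

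\subsection{The transition map}

Take $q^-\in\Gamma^0\cap W^u(O_1)$ and a later point $q^+\in\Gamma^0\cap W^s(O_2)$. Let $F_{12}:(x,w)\mapsto(y,v)$ be the iterate of $f$ that takes $q^-$ to $q^+$. Write $y=(y',y'')\in\R^k\times\R^u$. If $\partial y''/\partial w$ is invertible at $q^-$, then near this point $F_{12}$ has the cross-form
\begin{equation}\label{cross}
w=\xi(x,y''),\qquad v=\eta(x,y''),\qquad y'=\zeta(x,y''),\qquad \zeta(0,0)=0 .
\end{equation}
Let $J=\{i\le k:|\gamma_i|=|\gamma_k|\}$, so that $J=\{k\}$ or $J=\{k-1,k\}$. Let $\Pi_J$ be the projection of $\R^k$ onto the coordinate subspace $\R^J$.

\smallskip\noindent{\bf C2.} The matrix $\partial y''/\partial w$ is invertible at $q^-$, and $T=\Pi_J\,\partial_x\zeta(0,0)|_V:V\to\R^J$ has maximal rank.
\smallskip

Define a linear surjection $b:\R^{u+k}\to\R^k$ by
\[
b(y)=y'\quad\text{if }|\gamma_k|<|\gamma_{k+1}|,\qquad\quad
b(y)=y'-y_{k+1}\,\Pi_J\frac{\partial\zeta}{\partial y_{k+1}}(0,0)\quad\text{if }|\gamma_k|=|\gamma_{k+1}| .
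\]

\subsection{The heteroclinic manifold}

We identify $\Sigma=W^s(O_1)\cap W^u(O_2)$, by $\sigma\mapsto(x(\sigma),y(\sigma))$, with a closed subset of $\R^{s+k}\times\R^{u+k}$, and give it the topology of this subset. Near a point of transverse intersection it is a $k$-dimensional submanifold. We regard $h$ and $b$ as functions near the points of $\Sigma$. A point $\sigma\in\Sigma$ is \emph{regular} if the intersection is transverse at $\sigma$ and $db:T_\sigma\Sigma\to\R^k$ is invertible. Fix a point of $\Gamma^1\cap\Sigma$, and let $\Sigma_0$ be the connected component of $\Sigma$ containing it.

\smallskip\noindent{\bf C3.} The manifolds $W^s(O_1)$ and $W^u(O_2)$ are transverse everywhere, and $\Sigma_0$ contains a regular point.
\smallskip

\begin{lem}\label{lem:gen}
An arbitrarily $C^r$-small perturbation achieves C1 and C2 and makes the chosen point of $\Gamma^1$ regular. It preserves conditions (ii) and (iii) of Theorem~\ref{B}. A further small perturbation achieves C3. The new cycle is uniformly close to the old one.
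\end{lem}

\begin{proof}
Approximate $f$ by a map satisfying C1. Each of $\Gamma^0,\Gamma^1$ has a point with a neighborhood containing no other point of the cycle. Compact parts of $W^s$, $W^u$ and $W^{ss}$ depend continuously on the map, so small translations supported in these neighborhoods restore both connections, and condition (ii) if it held. In the same neighborhoods we can vary the derivative freely without moving the orbits. This gives C2 and regularity.

Finally, every orbit meeting $\Sigma$ passes through a compact fundamental domain of $W^u(O_2)$, and this domain is disjoint from $\cl\Gamma^0$. The usual Kupka--Smale argument, with perturbations supported near this domain, gives C3.
\end{proof}

\begin{lem}\label{lem:def}
Let $K\subset\Sigma$ be a compact set of transverse intersection points that meets each orbit at most once. Every $C^\infty$-small deformation of the embedding $\sigma\mapsto(x(\sigma),y(\sigma))$ near $K$ is realized by a $C^\infty$-small perturbation of $f$ that is trivial near $\cl\Gamma^0$.
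\end{lem}

\begin{proof}
The set $\cl\Gamma^0\cup\bigcup_{j\ne0}f^j(K)$ is compact and disjoint from $K$. Replace $f$ by $f\circ\varphi$, where $\varphi$ is close to the identity and supported in a small neighborhood of $K$. Near $K$ this leaves the coordinates $(y,v)$ unchanged and replaces $(x,w)$ by $(x,w)\circ\varphi$. If $(\tilde x,\tilde y)$ is the deformed embedding, choose $\varphi$ so that it takes the point with $(y,v)=(\tilde y(\sigma),0)$ to the point with $(x,w)=(\tilde x(\sigma),0)$ for all $\sigma$ near $K$.
\end{proof}

We call such perturbations \emph{deformations}. They do not change $T$ or $b$. They allow us to vary $T_\sigma\Sigma$ freely, without moving $\sigma$, and independently at points of different orbits.

Fix a small $\rho_0>0$ such that the boxes $\{|x|,|w|\le\rho_0\}$ and $\{|y|,|v|\le\rho_0\}$ lie well inside the linearizing charts. For $\sigma\in\Sigma$, let $n_1$ and $n_2$ be the least integers with $|A^{n_1}x(\sigma)|\le\rho_0/2$ and $|B^{-n_2}y(\sigma)|\le\rho_0/2$. Put $N_j=\tau_jn_j$. Then $N=N_1+N_2>0$ is the time that the orbit takes from $F_2^{-n_2}(\sigma)$ to $F_1^{n_1}(\sigma)$. The distances from $F_1^{n_1}(\sigma)$ to $W^{ss}_{loc}(O_1)$ and from $F_2^{-n_2}(\sigma)$ to $W^{uu}_{loc}(O_2)$ are
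\begin{equation}\label{dist}
d_1(\sigma)=e^{-\alpha_1N_1}|h(\sigma)|,\qquad d_2(\sigma)=e^{-\alpha_2N_2}|y^c(\sigma)| .
\end{equation}

\subsection{Main results}

\begin{thm}\label{T1}
If a $C^r$ diffeomorphism $f$ satisfies condition (ii) or (iii) of Theorem~\ref{B}, then $f\in\Rob^r$.
\end{thm}

\begin{thm}\label{T2}
Let $f$ satisfy C1--C3, and let $\kappa_1,\kappa_2\ge0$ satisfy
\begin{equation}\label{kappa}
\frac{\kappa_1}{\alpha_1}+\frac{\kappa_2}{\alpha_2}\Big(1+\frac\beta{\alpha_1}\Big)<1 .
\end{equation}
If $\inf_{\Sigma_0}d_je^{\kappa_jN}>0$ for $j=1,2$, then $f\in\Rob^\infty$.
\end{thm}

\begin{thm}\label{T3}
Let $f$ satisfy C1, and let $\inf_{\Sigma_0}d_1e^{\kappa N}=0$. Assume one of the following:
\begin{itemize}
\item[(a)] $r<\infty$ and $\kappa>(r-1)\chi_1$;
\item[(b)] $\kappa>\chi_1$;
\item[(c)] $\kappa=0$, and $\Sigma_0$ lies in a compact invariant set $K$ with $K\cap W^u(L_1)=L_1$.
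\end{itemize}
Then $f$ is a $C^r$-limit of $C^\infty$ diffeomorphisms that coincide with $f$ near $\cl\Gamma^0$ and satisfy $W^u(L_2)\cap W^{ss}(O_1)\ne\emptyset$.
\end{thm}

Applied to $f^{-1}$, Theorem~\ref{T3} gives the corresponding statement for $d_2$, $\chi_2$ and $W^{uu}(O_2)$.

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
The set $\Rob^r$ is invariant under inversion, so cases (ii) and (iii) of Theorem~\ref{B} are Theorem~\ref{T1}. In the other cases we first achieve C1--C3 by Lemma~\ref{lem:gen}.

The hypotheses of Theorem~\ref{A} are open. Take $\kappa_j$ slightly larger than $(r-1)\chi_j$ if $r<1+1/\Theta$, and slightly larger than $\chi_j$ otherwise. Then \eqref{kappa} holds.

In case (i) of Theorem~\ref{B} take $\kappa_1=\kappa_2=0$. Let $\mathcal N$ be a compact isolating neighborhood of $K$. The maximal invariant set in $\mathcal N$ varies upper semicontinuously with the map. After the perturbation it therefore still lies in the interior of $\mathcal N$ and misses fundamental domains of $W^u(L_1)$ and $W^s(L_2)$. It also contains the new orbit $\Gamma^1$. So (i) persists. Orbits of nearby points of $\Sigma$ are uniformly close, so $K\cap\Sigma$ is open and closed in $\Sigma$. Hence $\Sigma_0\subset K$.

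If both infima in Theorem~\ref{T2} are positive, that theorem applies. Otherwise Theorem~\ref{T3}, applied to $f$ or $f^{-1}$, approximates the map by diffeomorphisms satisfying (ii), and Theorem~\ref{T1} applies to them.
\end{proof}

\section{First-return maps}\label{sec:return}

In this section and the next two, $f$ satisfies C1 and C2.

\subsection{The limit relation}

We call a linear map $C:V\to\R^k$ \emph{admissible} if
\[
C=c\,R_2TR_1,\qquad c>0,\quad R_1\in SO(V),\quad R_2\in SO(\R^J),
\]
where $SO(1)$ is trivial. We call a matrix $U$ \emph{admissible} if $U=I$, or if $k=2$, $\gamma_1$ is non-real and $U$ is an integer power of the block of $B$ acting on $y'$.

\begin{lem}\label{lem:limit}
Fix an admissible $C$ and finitely many points of $\Sigma$. There are diffeomorphisms $f_{m,\nu}$, defined for large even $m$ and for $\nu$ in any given bounded subset of $\R^k$, that converge to $f$ in $C^\infty$ as $m\to\infty$ and have the following properties. Below, $z$ and $\bar z$ vary in small fixed neighborhoods of any two (possibly equal) of the given points, and convergence is in $C^1$, jointly with $\nu$.
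\begin{itemize}
\item[(1)] For each $l\in\mathbb Z$ there are maps $\Phi^l_m$ converging to
\begin{equation}\label{Phi}
\Phi^l(z,\bar z;\nu)=\big(w(z),\ v(\bar z),\ b(\bar z)-CA^lh(z)-\nu\big)\in\R^d ,
\end{equation}
such that $\{\Phi^l_m=0\}$ is an open piece of the graph of an iterate of $f_{m,\nu}$.
\item[(2)] For each admissible $U$ there are maps $\Psi_m$ converging to $\Psi(\bar z;\nu)=(v(\bar z),\,Ub(\bar z)-\nu)$ whose zeros lie in $W^u(L_1)$.
\item[(3)] There are maps $w_m$ converging to $w$ whose zeros lie in $W^s(O_1)$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\eps_m=|\gamma_k|^{-m}$. Choose an even $n=n(m)$ such that $|\lambda_1|^n/\eps_m$ stays bounded away from $0$ and $\infty$. Change by $O(1/m)$ the modulus of $\lambda_1$, its argument if it is non-real, and the arguments of the non-real numbers among $\gamma_1,\dots,\gamma_k$, together with their conjugates. We can do this so that the resulting matrices $A_m,B_m$ satisfy
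\[
A_m^n|_V=c\,\eps_mR_1,\qquad (B_m^{-m}y)'=D_m^{-1}y',\qquad D_m=R_2\operatorname{diag}(|\gamma_1|^m,\dots,|\gamma_k|^m),
\]
where $R_2$ acts trivially on the coordinates outside $J$. If $|\gamma_k|=|\gamma_{k+1}|$, this means that $B_m^{-m}$ multiplies both $y_k$ and $y_{k+1}$ by $\eps_m$.

Using a fixed cut-off function, replace $A,B$ by $A_m,B_m$ near $O_1,O_2$. The resulting maps $f_m$ converge to $f$ in $C^\infty$. Their transported coordinates and their functions \eqref{cross}, which we mark by the index $m$, converge as well. Now compose $f_m$ with a diffeomorphism that is supported in a small fixed ball around $q^+$ and, near $q^+$, translates $y'$ by
\[
\mu=D_m^{-1}\nu-\zeta_m(0,0)\longrightarrow0 .
\]
This defines $f_{m,\nu}$. The ball is chosen disjoint from the closures of the orbits of the given points, and from the rest of $\cl\Gamma^0$. Statement (3) is then clear.

Put $\tilde x=A_m^{n+l}x_m(z)$ and $\tilde y=(B_m^{-m}y_m(\bar z))''$. By \eqref{cross}, the point $z$ is taken to $\bar z$ by $n+l$ iterations of $F_1$, the transition along $\Gamma^0$, and $m$ iterations of $F_2$, provided that
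\begin{equation}\label{exact}
\begin{gathered}
w_m(z)-A_u^{-n-l}\xi_m(\tilde x,\tilde y)=0,\qquad v_m(\bar z)-B_s^m\eta_m(\tilde x,\tilde y)=0,\\
y_m'(\bar z)-D_m\big[\zeta_m(\tilde x,\tilde y)-\zeta_m(0,0)\big]-\nu=0 .
\end{gathered}
\end{equation}
Let $\Phi_m^l$ be the left-hand side of this system. Its first two components converge to $w(z)$ and $v(\bar z)$. For the third, note that $\eps_mD_m\to R_2\Pi_J$ and $\eps_m^{-1}\tilde x\to cR_1A^lh(z)$. Moreover, $\eps_m^{-1}\tilde y$ tends to $0$ if $|\gamma_k|<|\gamma_{k+1}|$, and to $(y_{k+1}(\bar z),0,\dots,0)$ otherwise. The nonlinear part of $\zeta_m$ contributes $O(\|D_m\|\eps_m^2)=O(\eps_m)$, together with its first derivatives. This gives \eqref{Phi}. Since $\Phi^l$ is a submersion, the zero set of $\Phi^l_m$ is $d$-dimensional, hence open in the graph.

For (2) with $U=I$, take the last two equations of \eqref{exact} with $\tilde x=0$. They say that $\bar z$ is an iterate of a point of $W^u(O_1)$ near $q^-$. If $U$ is the $l'$-th power of the block of $B$, use $m-l'$ iterations of $F_2$ in place of $m$. The term $y_m'(\bar z)$ is then replaced by $D_m(B_m^{l'-m}y_m(\bar z))'$, which tends to $Uy'(\bar z)=Ub(\bar z)$.
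\end{proof}

\subsection{Hyperbolic fixed points of a relation}

The limit relation is not the graph of a map, so we need the stable manifold theorem in the following form. An orbit of $\Phi$ is a sequence with $\Phi(z_j,z_{j+1};\nu)=0$.

\begin{lem}\label{lem:hyp}
Let $\Phi$ be a $C^1$ map with values in $\R^d$, and let $\Phi(\sigma,\sigma;\nu_0)=0$. Suppose that the polynomial
\[
\Delta(\varrho)=\det(\partial_z\Phi+\varrho\,\partial_{\bar z}\Phi),
\]
computed at this point, has $i$ roots inside the unit circle and none on it. Then every $C^1$-close relation has, for $\nu$ near $\nu_0$, a unique fixed point near $\sigma$, and its polynomial has the same property.

The points with a forward orbit staying near $\sigma$ form an $i$-dimensional disc $W^s_{loc}$. Those with a backward orbit staying near $\sigma$ form a $(d-i)$-dimensional disc $W^u_{loc}$. These orbits converge to the fixed point. The discs are $C^1$ jointly with $\nu$ and depend continuously, in $C^1$, on the relation. Their tangent spaces at the fixed point are the corresponding spaces of the linearized relation.
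\end{lem}

\begin{proof}
By the Weierstrass normal form of a regular pencil \cite[Chapter XII]{Ga}, linear changes of the variables and of the equations bring the linearized relation to the form $\bar p=Q_1p$, $q=Q_2\bar q$. Here $(p,q)\in\R^i\times\R^{d-i}$, and $\|Q_1\|,\|Q_2\|<1$ in suitable norms. By the implicit function theorem, every close relation is equivalent, in a fixed box, to $(\bar p,q)=G(p,\bar q;\nu)$, where $G$ is a contraction of the box.

For given $p_0$, the equations $(p_{j+1},q_j)=G(p_j,q_{j+1};\nu)$, $j\ge0$, form a fixed point problem for a uniform contraction on bounded sequences, and also on sequences converging to the fixed point of $G$. The solution is $C^1$ in $(p_0,\nu)$ and depends continuously, in $C^1$, on $G$. The graph of $q_0$ over $p_0$ is $W^s_{loc}$. Backward orbits are treated in the same way. The assertion on the roots is Rouch\'e's theorem.
\end{proof}

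For $\Phi^0_m$, a fixed point belongs to a periodic orbit $L$ of $f_{m,\nu}$. The roots of $\Delta$ are the multipliers of the return map, and the two discs lie in $W^s(L)$ and $W^u(L)$. As $m\to\infty$, the multipliers converge to the roots of the limit polynomial, and those in excess of its degree tend to infinity.

\section{Creating cycles of lower coindex. Proof of Theorem~\ref{T1}}\label{sec:local}

\subsection{A criterion}

For a regular point $\sigma$, put $H_\sigma=dh\circ(db)^{-1}:\R^k\to V$, both differentials being restricted to $T_\sigma\Sigma$. A deformation can change $H_\sigma$ by any small linear map.

\begin{prop}\label{prop}
Let $\sigma_0,\sigma_1\in\Sigma$ be regular, let $C$ and $U$ be admissible, and let $l\in\mathbb Z$. Suppose that
\begin{equation}\label{match}
CA^lh(\sigma_1)=Ch(\sigma_0)=b(\sigma_0)-Ub(\sigma_1).
\end{equation}
Suppose that $M=CH_{\sigma_0}$ has $e\ge1$ eigenvalues outside the unit circle and none on it. Let $\Pi$ be the spectral projection for these $e$ eigenvalues, put $M_1=CA^lH_{\sigma_1}U^{-1}$, and suppose that
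\begin{equation}\label{rank}
\operatorname{rank}\,\Pi\big(M_1-M(I-M)^{-1}\big)=e .
\end{equation}
Then $f$ is a $C^\infty$-limit of diffeomorphisms with a heterodimensional cycle between $L_1$ and a periodic orbit $L$ of index $u+e$. Of the unstable multipliers of $L$, exactly $e$ converge to the above eigenvalues of $M$, and the others tend to infinity.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:limit} with $\nu$ near $\nu_0=Ub(\sigma_1)$. By \eqref{match},
\[
\Psi(\sigma_1;\nu_0)=0,\qquad\Phi^l(\sigma_1,\sigma_0;\nu_0)=0,\qquad\Phi^0(\sigma_0,\sigma_0;\nu_0)=0 .
\]

\emph{The periodic orbit.} Since $\sigma_0$ is regular, $(w,v,t)$ with $t=b$ are coordinates near it. The linearization of $\Phi^0=0$ is
\[
\delta w=0,\qquad\delta\bar v=0,\qquad\delta\bar t=M\,\delta t+M'\delta v+\delta\nu
\]
for some matrix $M'$. Hence $\Delta(\varrho)=\pm\varrho^s\det(\varrho I-M)$. Lemma~\ref{lem:hyp} gives, for large $m$, a periodic orbit $L$ with the stated index and multipliers. For the limit relation,
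\[
T_{\sigma_0}W^s_{loc}=\{\delta w=0,\ \Pi(M\delta t+M'\delta v)=0\},\qquad
T_{\sigma_0}W^u_{loc}=\{\delta v=0,\ \delta t\in\operatorname{Im}\Pi\},
\]
and the fixed point moves with $\nu$ according to $\delta w=0$, $\delta v=0$, $\delta t=(I-M)^{-1}\delta\nu$.

\emph{The connection from $L$ to $L_1$.} The limit disc $W^u_{loc}$ meets $\{w=0\}$ transversely at $\sigma_0$. So $W^u(L)$ meets $W^s(L_1)$ for all large $m$ and all $\nu$ near $\nu_0$.

\emph{The connection from $L_1$ to $L$.} We look for $(z_1,z_2,\nu)$ near $(\sigma_1,\sigma_0,\nu_0)$ such that
\begin{equation}\label{system}
\Psi_m(z_1;\nu)=0,\qquad\Phi^l_m(z_1,z_2;\nu)=0,\qquad z_2\in W^s_{loc}(L).
\end{equation}
In the limit, the last condition consists of $w(z_2)=0$ and $e$ further equations. The first two conditions, together with $w(z_2)=0$, say that
\[
z_1,z_2\in\Sigma,\qquad Ub(z_1)=\nu,\qquad b(z_2)=CA^lh(z_1)+\nu .
\]
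As both points are regular, these equations determine $(z_1,z_2)$ non-degenerately as a function of $\nu$, with $\delta t(z_2)=(I+M_1)\delta\nu$. The linearization of the remaining $e$ equations is therefore equivalent to
\[
\Pi\big(I+M_1-(I-M)^{-1}\big)\delta\nu=0 .
\]
Since $(I-M)^{-1}-I=M(I-M)^{-1}$, this has rank $e$ by \eqref{rank}. Thus the limit of \eqref{system} is a submersion at its zero $(\sigma_1,\sigma_0,\nu_0)$, and \eqref{system} has a solution near this zero for all large $m$. Then $z_1\in W^u(L_1)\cap W^s(L)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}

By Lemma~\ref{lem:gen}, we may assume C1, C2, and that $\Gamma^1$ contains a regular point $\sigma$. We use Proposition~\ref{prop} with $\sigma_0=\sigma_1=\sigma$ and $l=0$. Let $H$ be the restriction of $H_\sigma$ to $\R^J$. The non-zero eigenvalues of $M$ are those of $CH:\R^J\to\R^J$.

We use an elementary fact. If an invertible real $2\times2$ matrix has distinct singular values, then its product with a suitable rotation is symmetric, and so has real eigenvalues of different moduli.

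\smallskip\noindent\emph{Case 1: either (ii) holds, or (iii) holds and $J=\{k\}$.}
Under (ii) we have $h(\sigma)=0$, and we take $R_1=I$. Under (iii), $T$ is a linear functional on the plane $V$, and we choose $R_1$ with $TR_1h(\sigma)=0$. In both situations $Ch(\sigma)=0$ for all $c$ and $R_2$, so \eqref{match} holds with $U=I$.

If $T$ has rank 1, take $R_2=I$, make the trace of $TR_1H$ non-zero by a deformation, and take $c$ large. If $T$ has rank 2, make $TH$ invertible with distinct singular values. Then choose $R_2$ so that $R_2TH$ has eigenvalues of different moduli, and choose $c$ so that one eigenvalue of $CH$ is outside the unit circle and the other inside. Either way $e=1$. As $M_1=M$, we have
\[
M_1-M(I-M)^{-1}=-M^2(I-M)^{-1},
\]
which is invertible on $\operatorname{Im}\Pi$. So \eqref{rank} holds. We obtain a cycle of coindex 1, and (LT) applies.

\smallskip\noindent\emph{Case 2: (iii) holds, $k=2$ and $J=\{1,2\}$.}
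By a deformation, make $h(\sigma)$ and $b(\sigma)$ non-zero, and $TH$ invertible with distinct singular values. Take $R_1=I$, and let $U$ be the $l'$-th power of the block of $B$ acting on $y'$. Equation \eqref{match} reads
\[
c\,R_2Th(\sigma)=(I-U)\,b(\sigma),
\]
and it determines $c$ and $R_2$. As $l'\to+\infty$, the number $c$ tends to infinity, and by C1 the rotations $R_2$ are dense in $SO(2)$. Hence for some $l'$ the eigenvalues of $M=cR_2TH$ are real, have different moduli, and lie outside the unit circle. Here
\[
M_1-M(I-M)^{-1}=M(I-M)^{-1}(I-M-U)\,U^{-1},
\]
and a further deformation of $H$ makes $I-M-U$ invertible.

Proposition~\ref{prop} gives a cycle of coindex 2 between $L_1$ and an orbit $L$ whose two weakest unstable multipliers have different moduli. The central multiplier of $L_1$ is still simple and non-real. So the new cycle falls under Case 1. \qed

\section{Level sets in the heteroclinic manifold. Proof of Theorem~\ref{T2}}\label{sec:global}

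\subsection{A proper projection}

By Theorem~\ref{T1}, we may assume that neither $f$ nor $f^{-1}$ satisfies (iii). Two cases remain.
\begin{itemize}
\item The \emph{real case}: $\dim V=1$, and $\gamma_1$ is real if $k=2$.
\item The \emph{non-real case}: $\dim V=2$, $J=\{k-1,k\}$ and $k\ge3$.
\end{itemize}
In both cases the coordinates $y_i$ with $i\le k$, $i\notin J$, include those of $y^c$.

Let $E=T(V)\subset\R^J$, so that $\dim E=\dim V$, and let $b^\flat:\Sigma_0\to\R^k/E$ be the map $b$ taken modulo $E$. It is a submersion at regular points, so by C3 and Sard's theorem it attains a regular value. Let $S$ be a connected component of the preimage of this value. Then $S$ is a manifold without boundary, of dimension $\dim V$, and it is closed in $\R^{s+k}\times\R^{u+k}$.

On $S$, the vector $y^c$ is constant. It is non-zero because $d_2>0$, and $h$ does not vanish because $d_1>0$. If $\sigma$ and $f^j(\sigma)$ both lie in $S$, then $\tau_2$ divides $j$ and $|y^c|=|\gamma_1|^{j/\tau_2}|y^c|$, so $j=0$. Hence Lemma~\ref{lem:def} applies to every compact subset of $S$.

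\begin{lem}\label{lem:proper}
The map $h:S\to V$ is proper, and $|b|=o(|h|)$ as $|h|\to\infty$ on $S$.
\end{lem}

\begin{proof}
On $S$ we have $\const\cdot e^{-\kappa_2N}\le d_2\le\rho_0$, and $y^c$ is a non-zero constant. By \eqref{dist},
\[
-\const\le N_2\le\frac{\kappa_2}{\alpha_2}N+\const .
\]
The lower bound on $d_1$ and the identity $N_1=N-N_2$ now give
\[
\ln|h|\ge\alpha_1N_1-\kappa_1N-\const\ge\theta N-\const,\qquad\theta=\alpha_1\Big(1-\frac{\kappa_2}{\alpha_2}\Big)-\kappa_1 .
\]
Inequality \eqref{kappa} says that $\theta>\beta\kappa_2/\alpha_2$; in particular $\theta>0$. So a bound on $|h|$ bounds $N$ from above. It then bounds $N_2$ and $N_1$ from above, and therefore bounds $x$ and $y$. This proves properness.

The map $b$ involves only coordinates $y_i$ with $|\gamma_i|\le|\gamma_k|$. Hence
\[
|b|\le\const\cdot e^{\beta\max(N_2,0)}\le\const\cdot e^{\beta\kappa_2N/\alpha_2}\le\const\cdot|h|^{\beta\kappa_2/(\alpha_2\theta)},
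\]
and the last exponent is less than 1.
\end{proof}

\subsection{The real case}

Here $S$ is a circle or a line. Identify $V$ with $\R$ so that $h>0$ on $S$. Let $e_0=T(1)$, which spans $E$. Choose a linear functional on $\R^k$ equal to 1 at $e_0$, and let $g$ be its composition with $b$. Thus $b^\flat$ and $g$ together determine $b$. We take $R_2=I$, so that $Ch=c\,h\,e_0$. All deformations below preserve $b^\flat$.

\begin{lem}\label{lem:pair}
After an arbitrarily small deformation, there are points $\sigma_0\ne\sigma_1$ of $S$, an even integer $l$ and a number $\eps\ge0$ such that
\[
\lambda_1^l\,h(\sigma_1)=h(\sigma_0),\qquad g(\sigma_0)-g(\sigma_1)>\eps\,h(\sigma_0),\qquad dg=\eps\,dh\ \text{ on }T_{\sigma_0}S .
\]
\end{lem}

\begin{proof}
Suppose first that $g$ attains its maximum on $S$ at a point $\sigma_0$. We take $\eps=0$ and $l=0$. If $S$ is a circle, let $K=S$. Otherwise, by properness, there is a compact arc $K\ni\sigma_0$ with $h>h(\sigma_0)$ at both ends. Deform $x$ near $\sigma_0$, keeping $x(\sigma_0)$, so that $dh\ne0$ on $T_{\sigma_0}S$. Then $h$ crosses the value $h(\sigma_0)$ at $\sigma_0$, so it takes this value at a second point $\sigma_1\in K$. We have $g(\sigma_1)\le g(\sigma_0)$, and a deformation of $y$ near $\sigma_1$ makes the inequality strict.

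Suppose now that the maximum is not attained. Then $S$ is a line, and $h\to\infty$ at its ends. Choose a compact arc $K$ such that $h(K)$ contains an interval $[h_0,\lambda_1^{-2}h_0]$. There is a point $\sigma_*\in S$ with $g(\sigma_*)>\max_Kg$. Take $\eps>0$ so small that $g(\sigma_*)-\eps h(\sigma_*)>\max_Kg$. By Lemma~\ref{lem:proper}, the function $g-\eps h$ attains its maximum on $S$ at some point $\sigma_0$. At this point $dg=\eps\,dh$ and
\[
g(\sigma_0)-\eps h(\sigma_0)>\max_Kg .
\]
By the choice of $K$, there are $\sigma_1\in K$ and an even $l$ with $\lambda_1^lh(\sigma_1)=h(\sigma_0)$.
\end{proof}

Put
\[
c=\frac{g(\sigma_0)-g(\sigma_1)}{h(\sigma_0)}>\eps .
\]
Since $b^\flat(\sigma_0)=b^\flat(\sigma_1)$, condition \eqref{match} holds with $U=I$. The two points lie on different orbits, so we can deform the tangent spaces at them independently. We make $\sigma_1$ regular, and we arrange that
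\[
0<|dg|<c\,|dh|\quad\text{on }T_{\sigma_0}S .
\]
This is possible because $dg=\eps\,dh$ there and $\eps<c$; if both differentials vanish, we first make $dh$ non-zero. Then $\sigma_0$ is regular as well.

The matrix $M$ has image $E$, and $Me_0=c\,(dh/dg)\,e_0$, where the ratio is taken on $T_{\sigma_0}S$. Thus $e=1$ and $\operatorname{Im}\Pi=E$. A deformation at $\sigma_1$ changes $M_1$ by an arbitrary small linear map $\R^k\to E$ and does not change $M$, so we can achieve \eqref{rank}. Proposition~\ref{prop} gives a cycle of coindex 1, and (LT) applies.

\subsection{The non-real case}\label{sec:focus}

Here $S$ is a surface and $T$ is invertible. A proper local diffeomorphism from $S$ to the plane $V$ would be surjective, whereas $h$ omits the value $0$. So $h|_S$ has a critical point $\sigma_*$. After a deformation, $\sigma_*$ is a regular point of $\Sigma$ and a fold point of $h|_S$. The latter means that $d(h|_S)$ has rank 1, and the second derivative along its kernel is not in its image.

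\smallskip\noindent\emph{Rescaling.}
Near $\sigma_*$ use the coordinates $(w,v,t^\flat,p,q)$, where $b-b(\sigma_*)=(t^\flat,p,q)\in\R^{k-2}\times\R^J$. Choose the linear coordinates $(p,q)$ in $\R^J$ so that the $p$-axis is the kernel of $d(h|_S)$. Take $R_1=I$, and choose $R_2$ so that the image of $R_2T\,d(h|_S)$ is also the $p$-axis. On $S=\{w=0,v=0,t^\flat=0\}$ we then have
\[
R_2T\big(h-h(\sigma_*)\big)=\big(a_1q+O(p^2+q^2),\ \ a_2p^2+O(|pq|+q^2+|p|^3)\big),\qquad a_1a_2\ne0 .
\]
For large $c$, scale $w$, $v$ and $t^\flat$ by $c^{-5}$, keeping the same letters, and put
\[
p=-\frac{X}{a_1a_2c^2},\qquad q=-\frac{Y}{a_1^2a_2c^3},\qquad
\nu=b(\sigma_*)-Ch(\sigma_*)-\Big(0,\,0,\,\frac{a}{a_1^2a_2c^3}\Big),
\]
where $a$ is a new parameter. Divide each equation of $\Phi^0=0$ by the corresponding scale factor. Up to terms that are $O(1/c)$ in $C^1$ on bounded sets, the relation becomes
\begin{equation}\label{model}
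w=0,\qquad\bar v=0,\qquad\bar t^\flat=0,\qquad\bar X=Y,\qquad\bar Y=a-X^2 .
\end{equation}
Let $c\to\infty$, and let $m\to\infty$ sufficiently fast. We obtain families of diffeomorphisms, with parameter $a$, that converge to $f$ and whose rescaled return relations converge to \eqref{model} in $C^1$.

\smallskip\noindent\emph{The periodic orbit.}
Let $\phi(X)=a-X^2$, and let $X_a$ be the positive fixed point of $\phi$. Since $a=X_a+X_a^2$,
\begin{equation}\label{mis}
a^2-a-X_a=X_a\,(X_a^3+2X_a^2-2).
\end{equation}
This expression changes sign at a value $a_*>1$, with $X_{a_*}\in(0.8,0.9)$. We consider $a$ near $a_*$.

The relation \eqref{model} has the fixed point $X=Y=X_a$, with $\Delta(\varrho)=\pm\varrho^{s+k-2}(\varrho^2+2X_a)$ and
\[
W^u_{loc}=\{v=0,\ t^\flat=0\},\qquad W^s_{loc}=\{w=0,\ X=Y=X_a\}.
\]
By Lemma~\ref{lem:hyp}, the diffeomorphisms have a hyperbolic periodic orbit $L$. Two of its multipliers are close to $\pm i\sqrt{2X_a}$, the other unstable ones are arbitrarily large, and the stable ones are arbitrarily small. So $L$ satisfies the conditions on the multipliers in (LLST).

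\smallskip\noindent\emph{The tangency.}
The inverse branch $\psi(X)=\sqrt{a-X}$ is decreasing and maps $[0,\sqrt a\,]$ into itself. The orbit of period two of $\phi$ is $\frac12(1\pm\sqrt{4a-3})$, and it has a negative point. Hence $\psi$ has no orbit of period two in this interval, and $\psi^j(0)\to X_a$. Fix $j$ large. At $a=a_*$, by \eqref{mis}, the map $\phi$ has the orbit
\[
\psi^j(0)\mapsto\dots\mapsto\psi(0)\mapsto0\mapsto a\mapsto-X_a\mapsto X_a .
\]
The second iterate of $(X,Y)\mapsto(Y,a-X^2)$ is $\phi\times\phi$. So \eqref{model} has a homoclinic chain $z_0,\dots,z_{2j+6}$, with $z_0\in W^u_{loc}$ at $(X_0,Y_0)=(\psi^j(0),X_a)$ and $z_{2j+6}\in W^s_{loc}$.

For $a$ near $a_*$, the nearby chains of \eqref{model} from $W^u_{loc}$ to $W^s_{loc}$ correspond to the solutions of $\phi^{j+3}(X_0)=\phi^{j+3}(Y_0)=X_a$; all other variables are determined non-degenerately. The equation for $Y_0$ has the simple solution $Y_0=X_a$. In the local coordinate $Z=\phi^j(X_0)$, the equation for $X_0$ is $\phi^2(Z)=-X_a$, that is,
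\[
Z^2=a-\sqrt{a+X_a}.
\]
By \eqref{mis}, the right-hand side changes sign at $a_*$.

It follows that there are a small compact neighborhood $\mathcal K$ of the chain and an interval $[a_-,a_+]\ni a_*$ with three properties. There is no homoclinic chain in $\mathcal K$ at $a_-$. There is a non-degenerate one at $a_+$. There is none on $\partial\mathcal K$ for any $a\in[a_-,a_+]$. These properties pass to $C^1$-close relations, hence to our families of diffeomorphisms.

For such a family, take the least $a\in[a_-,a_+]$ for which $\mathcal K$ contains a homoclinic chain. Then $a>a_-$, and the chain is in the interior of $\mathcal K$. The corresponding homoclinic orbit of $L$ is not transverse, since otherwise it would persist for smaller $a$. By (LLST), this diffeomorphism belongs to $\Rob^\infty$. Therefore $f\in\Rob^\infty$, and Theorem~\ref{T2} is proved. \qed

\section{Connecting to the strong-stable manifold. Proof of Theorem~\ref{T3}}\label{sec:closing}

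Choose a sequence in $\Sigma_0$ along which $d_1e^{\kappa N}\to0$. We may assume $d_1>0$, since otherwise there is nothing to prove. For a term $\sigma$ of the sequence, let $\hat z=F_1^{n_1}(\sigma)$, and let $\hat p$ be the point of $W^{ss}_{loc}(O_1)$ obtained by setting the $h$-coordinate of $\hat z$ to zero. Thus $|\hat z-\hat p|=d_1$. Passing to a subsequence, we may assume that $\hat z$ converges to a point $z_*\in W^{ss}_{loc}(O_1)\setminus\{O_1\}$.

\subsection{Returns of a heteroclinic orbit}

Let $\mathcal B$ be a ball of radius $\rho\le\rho_0/2$ around $z_*$. We take $\rho$ so small that $\mathcal B$ is disjoint from $\cl\Gamma^0$, and that $|Ax|<|\tilde x|$ for any two points $(x,w),(\tilde x,\tilde w)$ of $\mathcal B$. Then the forward orbit of a point of $\mathcal B\cap\{w=0\}$ never returns to $\mathcal B$.

Call a point of the orbit of $\sigma$ a \emph{visit} if it lies in $\mathcal B$ and precedes $\hat z$. All visits occur during the $N$ iterations before $\hat z$, because the earlier points are close to $L_2$. Let $w_1,\dots,w_n$ be the $w$-coordinates of the visits. They are non-zero, and $n\le N$.

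After a visit, the orbit cannot return to $\mathcal B$ until its $w$-coordinate has exceeded $\rho_0$. Since $\|A_u\|=e^{\chi_1\tau_1}$, this takes at least $\chi_1^{-1}\ln(\rho_0/|w_i|)$ iterations of $f$. Therefore
\begin{equation}\label{budget}
\sum_{i=1}^n\ln\frac{\rho_0}{|w_i|}\le\chi_1N .
\end{equation}

We shall construct a $C^\infty$ diffeomorphism $\varphi$, supported in $\mathcal B$ and $C^r$-close to the identity, that takes some point of the orbit of $\sigma$ to $\hat p$ and fixes all earlier points of this orbit. Then $f\circ\varphi$ has an orbit in $W^u(L_2)\cap W^{ss}(O_1)$, as required.

\subsection{Cases (b) and (c)}

Fix a smooth function $\omega$, supported in $\mathcal B$ and equal to 1 near $z_*$. Put
\[
\varphi(z)=z+\omega(z)\prod_{i=1}^n\Big(1-\frac{\langle w(z),w_i\rangle}{|w_i|^2}\Big)\,(\hat p-\hat z).
\]
This map fixes every visit and takes $\hat z$ to $\hat p$. On $\mathcal B$, the $i$-th factor is bounded by $2\rho/|w_i|\le\rho_0/|w_i|$, its gradient is bounded by $1/|w_i|$, and its higher derivatives vanish. By \eqref{budget}, for every integer $j\ge0$,
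\[
\|\varphi-\mathrm{id}\|_{C^j}\le\const(j)\cdot N^je^{\chi_1N}d_1 .
\]
In case (b) the right-hand side tends to zero, because $\kappa>\chi_1$ and $d_1e^{\kappa N}\to0$.

In case (c) there are no visits if $\rho$ is small enough. Indeed, a visit has $|w|\le\rho$, so its orbit contains a point with $\rho_0e^{-\chi_1\tau_1}\le|w|\le\rho_0$ and with $|x|$ as small as we like when $\rho$ is small. If visits existed for arbitrarily small $\rho$, the compact set $K$ would contain a point of $W^u_{loc}(O_1)\setminus\{O_1\}$. So the product is empty, and $\|\varphi-\mathrm{id}\|_{C^j}\le\const(j)\cdot d_1\to0$.

\subsection{Case (a)}

Choose $r'>r$ with $(r'-1)\chi_1<\kappa$. Since $\sum_{i\ge1}(r')^{-i}=1/(r'-1)$, there is an integer $I$ such that
\[
\sum_{i=1}^I(r')^{-i}\ge\frac{\chi_1}{\kappa}.
\]
For $0\le i\le I$, put $\delta_i=d_1^{\,1/(r')^i}$. These radii increase with $i$, and all of them tend to zero along our sequence. Let $z_i$ be the earliest point of the orbit of $\sigma$ in the closed ball of radius $\delta_i$ around $\hat p$. It exists because $\hat z$ lies in this ball. Either $z_{i+1}=z_i$, or $z_{i+1}$ precedes $z_i$.

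Suppose that $z_{i+1}\ne z_i$ for all $i<I$. Then $z_1,\dots,z_I$ are distinct visits, and $|w(z_i)|\le\delta_i$. By \eqref{budget},
\[
\chi_1N\ge I\ln\rho_0+\frac{\chi_1}{\kappa}\ln\frac1{d_1}.
\]
This bounds $d_1e^{\kappa N}$ from below by a positive constant, which is false far enough along the sequence.

Hence $z_{i+1}=z_i$ for some $i<I$. Thus $z_i$ is within $\delta_i$ of $\hat p$, while no earlier point of its orbit is within $\delta_{i+1}$ of $\hat p$. Let $\varphi$ be the translation by $\hat p-z_i$, multiplied by a standard bump function supported in the ball of radius $\delta_{i+1}$ around $\hat p$. Then
\[
\|\varphi-\mathrm{id}\|_{C^r}\le\const\cdot\delta_i\,\delta_{i+1}^{-r}=\const\cdot\delta_{i+1}^{\,r'-r}\longrightarrow0 .
\]
This proves Theorem~\ref{T3}. \qed

\end{document}
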